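\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{theorem}
\renewcommand{\theequation}{E\thetheorem.\arabic{equation}}

\newcommand{\kk}{\Bbbk}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\Supp}{Supp}

\begin{document}

\title{Weighted potentials in dimension four and Gizatullin's conjecture}
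\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Gizatullin's conjecture that every automorphism of the complement of a smooth cubic surface in $\PP^3$ is linear, together with its analogue for del Pezzo surfaces of degree two. More generally, let $\Phi$ be a weighted polynomial in four variables whose leading form defines a smooth del Pezzo surface of degree at most three in its anticanonical embedding. We show that every isomorphism between algebras of the form $\kk[x_0,x_1,x_2,x_3]/(\Phi)$ preserves degrees. The proof carries the method of Poisson valuations over to a Jacobian bracket of negative degree.
\end{abstract}

\maketitle

\section*{Introduction}

Let $S$ be a smooth surface in $\PP^3$. If $\deg S\le 2$, the affine variety $\PP^3\setminus S$ has many nonlinear automorphisms. If $\deg S\ge 4$, it has none, because $S$ is not ruled and so cannot be contracted by a Cremona transformation. Gizatullin's conjecture asserts that there are none when $\deg S=3$; see \cite{FR, CDP} and the survey \cite{CPPZ}. A closely related problem is to find the automorphisms of affine cubic threefolds such as $x_0^3+x_1^3+x_2^3+x_3^3=1$.

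With one variable fewer, the corresponding algebras are quotients of elliptic Poisson algebras, whose automorphisms were studied in \cite{MTU}. Huang, Tang, Wang and Zhang \cite[Theorem 0.5]{HTWZ1} treated the three weighted elliptic potentials by means of Poisson valuations. The bracket singles out one or two valuations of the fraction field. An automorphism has to permute them, and therefore respects the degree filtration. The theory of such valuations is developed in \cite{HTWZ2, GZ}, and for Nambu--Poisson algebras in \cite{HTWZ3}. Here we apply this idea to potentials with one more variable of degree one.

The base field $\kk$ is algebraically closed and has characteristic zero.

\subsection{General setup}
We use the following assumptions in the whole paper.

\begin{hypothesis}\label{hyp}
\
\begin{enumerate}
\item $A=\kk[x_0,x_1,x_2,x_3]$ is graded by $\deg x_i=d_i$, and $(d_0,d_1,d_2,d_3;n)$ is one of
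\[(1,1,1,1;3),\qquad (1,1,2,1;4),\qquad (1,2,3,1;6).\]
In each case $\sum d_i=n+1$.
\item $\Omega\in A$, the \emph{potential}, is homogeneous of degree $n$ and has an isolated singularity.
\item $\Phi\in A$ satisfies $\deg(\Phi-\Omega)<n$. We put $P_\Phi=A/(\Phi)$.
\item $\PP=\Proj A$ and $S=\{\Omega=0\}\subset\PP$.
\end{enumerate}
\end{hypothesis}

For $n=3,4,6$, the surface $S$ is a smooth del Pezzo surface of degree $3,2,1$ respectively, and all such surfaces occur. We write $\Omega',\Phi',S'$ for a second set of data in the same graded algebra $A$.

\subsection{Automorphism problem}
An automorphism $\theta$ of $A$ is \emph{filtered} if $\deg\theta(f)=\deg f$ for all $f$. For $n=3$ this means that $\theta$ is an affine transformation.

\begin{theorem}[Theorem \ref{thm:filtered}]\label{thm:A}
Every algebra isomorphism $P_{\Phi'}\to P_\Phi$ is induced by a filtered automorphism $\theta$ of $A$ with $\theta(\Phi')\in\kk^\times\Phi$.
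\end{theorem}

For instance, if $V\subset\PP^4$ is a cubic threefold and $S$ is a smooth hyperplane section, then every automorphism of $V\setminus S$ comes from $\mathrm{PGL}_5$. For the fibers of a potential the result takes a sharper form.

\begin{theorem}[Theorem \ref{thm:graded}]\label{thm:B}
Let $G_\Omega$ be the group of graded automorphisms of $A$ that fix $\Omega$.
\begin{enumerate}
\item The group $G_\Omega$ is finite, and $\Aut(P_{\Omega-\xi})=G_\Omega$ for all $\xi\in\kk^\times$.
\item Every automorphism of $A$ that preserves $\Omega$ up to a scalar is graded.
\end{enumerate}
\end{theorem}

\subsection{Complements of del Pezzo surfaces}
The case $n=3$ of the next theorem is Gizatullin's conjecture.

\begin{theorem}[Theorem \ref{thm:complement}]\label{thm:C}
Every isomorphism $\PP\setminus S\to\PP\setminus S'$ extends to an automorphism of $\PP$. In particular, $\Aut(\PP\setminus S)=\Aut(\PP,S)$, and this group is finite.
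\end{theorem}

The closest earlier work is that of Cheltsov, Dubouloz and Park \cite{CDP}. They proved $\Aut(\PP\setminus S)=\Aut(\PP,S)$ for $n=6$. For $n=3,4$ they showed that $\Aut(\PP\setminus S)$ has no nontrivial connected algebraic subgroup. Dubouloz and Kishimoto \cite{DK} excluded cylinders in complements of hyperplane sections of smooth cubic threefolds. The cones $\Spec P_\Omega$ carry no additive group action \cite{KPZ, CPW}, so their automorphisms are graded by \cite{AG}. That last deduction depends on the torus acting on the cone, and is not available for $P_{\Omega-1}$. To our knowledge, the cases $n=3,4$ of Theorems \ref{thm:A} and \ref{thm:C} were open.

\subsection{Valuations of negative weight}
The Jacobian bracket of $P_\Phi$ lowers degrees by one, so $-\deg$ is a valuation of weight $-1$. Unlike in the elliptic case, there are infinitely many valuations of the same weight, and counting them tells us nothing. Instead, we bound them by an explicit family.

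Each point of $S$ where an anticanonical curve has a singularity worse than a node gives a segment of weighted degree functions on $P_\Phi$, starting at $\deg$. Along the segment, $\Phi$ degenerates to one of the six potentials in Table \ref{tab}. Theorem \ref{thm:bound} says that these segments control every divisorial valuation of weight $-1$ that is negative on nonconstant functions. The reason is that the Kleinian singularities in the last column are of type $D$ or $E$, so that their groups have no fixed point on $\PP^1$.

\begin{table}[ht]
\caption{The potentials $\Omega_0=x_0x_3^{n-1}+G$ and their second gradings}\label{tab}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|c|c|c|c|c|}\hline
$n$ & $(d_0,d_1,d_2,d_3)$ & $G$ & $(e_0,e_1,e_2,e_3)$ & type of $x_3^{n-1}+G=0$\\ \hline
$3$ & $(1,1,1,1)$ & $x_1^3+x_2^3$ & $(0,2,2,3)$ & $D_4$\\
$3$ & $(1,1,1,1)$ & $x_1^2x_3+x_1x_2^2$ & $(0,2,3,4)$ & $D_5$\\
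$3$ & $(1,1,1,1)$ & $x_1^2x_3+x_2^3$ & $(0,3,4,6)$ & $E_6$\\ \hline
$4$ & $(1,1,2,1)$ & $x_1^4+x_2^2$ & $(0,3,6,4)$ & $E_6$\\
$4$ & $(1,1,2,1)$ & $x_1^3x_3+x_2^2$ & $(0,4,9,6)$ & $E_7$\\ \hline
$6$ & $(1,2,3,1)$ & $x_1^3+x_2^2$ & $(0,10,15,6)$ & $E_8$\\ \hline
\end{tabular}
\end{table}

Several ingredients come from elsewhere. Lemma \ref{lem:compare} is a form of the Noether--Fano method, which was combined with inversion of adjunction for this problem in \cite{CDP}. We use the theorem of Cheltsov, Park and Won on anticanonical divisors, and their convexity argument \cite{CPW}. The equivariant use of connectedness in Lemma \ref{lem:plane} is familiar from the theory of exceptional singularities; see \cite{CS}. Comparing valuations at infinity with monomial ones is in the spirit of \cite{FJ}.

The paper has four sections. Section 1 collects what we need about valuations and log canonical pairs. Section 2 derives Table \ref{tab}. Section 3 proves the bound on valuations, and Section 4 deduces Theorems \ref{thm:A}--\ref{thm:C}.

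\section{Preliminaries}

\subsection{Terminology}
We follow \cite{KM} for singularities of pairs. We abbreviate log canonical to \emph{lc}, and allow negative coefficients unless a divisor is said to be effective. Three known results will be used.

\begin{theorem}[Inversion of adjunction \cite{Ka}]\label{thm:ioa}
Let $\mathcal X$ be a normal Gorenstein variety and $Y\subset\mathcal X$ a normal prime Cartier divisor. Let $B$ be an effective $\QQ$-Cartier $\QQ$-divisor whose support does not contain $Y$. If $(Y,B|_Y)$ is lc, then $(\mathcal X,Y+B)$ is lc near $Y$.
\end{theorem}

\begin{theorem}[{Koll\'ar--Shokurov \cite[Theorem 17.4]{Ko}}]\label{thm:conn}
Let $B$ be an effective $\QQ$-divisor on a smooth projective variety $Y$ such that $-(K_Y+B)$ is ample. Then the locus where $(Y,B)$ is not klt is connected.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.12]{CPW}}]\label{thm:cpw}
Let $S$ be a smooth del Pezzo surface of degree at most three, and let $D\sim_\QQ-K_S$ be effective. Suppose that $(S,D)$ is not lc at a point $p$. Then there is a unique $T\in|-K_S|$ such that $(S,T)$ is not lc at $p$, and the support of $D$ contains every component of $T$.
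\end{theorem}

Since $\Omega$ has an isolated singularity, it contains the monomial $x_i^{n/d_i}$ whenever $d_i>1$. Hence $S$ avoids the singular points of $\PP$, and $\Spec P_\Omega\setminus\{0\}\to S$ is a $\mathbb G_m$-bundle. We have $-K_S=\mathcal O_S(1)$, and the members of $|-K_S|$ are cut out by forms of degree one.

\subsection{Weights of valuations}
A valuation of a function field $K$ is \emph{divisorial} if it equals $c\ord_E$, where $c\in\QQ_{>0}$ and $E$ is a prime divisor on a normal model of $K$.

\begin{definition}
Let $\eta\neq0$ be a rational differential form of top degree on $K$.
\begin{enumerate}
\item The \emph{weight} of $\nu=c\ord_E$ is $w_\eta(\nu)=c(\ord_E\eta+1)$.
\item For $f\in K^\times$ and $t\in\QQ_{>0}$, we call $\eta/f^t$ \emph{logarithmic} if $w_\eta(\nu)-t\nu(f)\ge0$ for every divisorial valuation $\nu$ of $K$.
\end{enumerate}
\end{definition}

Note that $w_{g\eta}(\nu)=w_\eta(\nu)+\nu(g)$. Suppose that $\eta$ generates the canonical sheaf of a normal Gorenstein model $Y$ and that $\nu$ has a center on $Y$. Then the log discrepancy of $\nu$ for a pair $(Y,B)$ is $w_\eta(\nu)-\nu(B)$. In particular, if $\eta/f^t$ is logarithmic, then $(Y,t\divv f)$ is lc. If instead $Y$ is a smooth projective model, then $\eta/f^t$ is logarithmic exactly when $(Y,t\divv f-\divv\eta)$ is lc.

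\begin{lemma}\label{lem:weights}
Let $z$ be an indeterminate and $\tilde\eta=\eta\wedge dz/z$.
\begin{enumerate}
\item If $\eta/f^t$ becomes logarithmic over a finite extension of $K$, then it is logarithmic.
\item If $\eta/f^t$ is logarithmic, then so is $\tilde\eta/f^t$ on $K(z)$.
\item Let $\nu$ be divisorial and $\lambda\in\QQ_{>0}$. The valuation of $K(z)$ given by $\tilde\nu(\sum f_jz^j)=\min_j(\nu(f_j)+j\lambda)$ is divisorial, and $w_{\tilde\eta}(\tilde\nu)=w_\eta(\nu)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A divisorial valuation extends to a divisorial valuation of the larger field. The extension has the same weight by the Hurwitz formula.

(2) Choose a smooth projective model $Y$ on which $t\divv f-\divv\eta$ has simple normal crossing support. Its coefficients are at most one. Both properties persist for $t\divv f-\divv\tilde\eta$ on $Y\times\PP^1$.

(3) Write $\nu=c\ord_E$, and let $y$ be a local equation of $E$. Then $\tilde\nu$ is monomial in $(y,z)$ with rational weights $(c,\lambda)$. So it is divisorial, with log discrepancy $c+\lambda$. Near its center, $\tilde\eta$ is $y^{\ord_E\eta}z^{-1}$ times a generator of the canonical sheaf, and the formula follows.
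\end{proof}

The hypersurface $\Spec P_\Phi$ has finitely many singular points, so it is a normal variety. It carries the Nambu--Poisson bracket
\[\{f,g,k\}=\det\frac{\partial(f,g,k,\Phi)}{\partial(x_0,x_1,x_2,x_3)}.\]
The identity $df\wedge dg\wedge dk=\{f,g,k\}\,\omega$ defines the residue form
\[\omega=\pm\frac{dx_1\wedge dx_2\wedge dx_3}{\partial_0\Phi},\]
which generates the canonical sheaf. We write $w=w_\omega$.

The form $d\log f\wedge d\log g\wedge d\log k$ has at most a simple pole along any prime divisor, and it has a pole there for suitable $f,g,k$. Thus $w(\nu)$ is the least number $w$ for which
\[\nu(\{f,g,k\})\ge\nu(f)+\nu(g)+\nu(k)-w\quad\text{for all }f,g,k.\]
This is the inequality that defines a $w$-valuation in \cite{HTWZ2, HTWZ3}. By the Leibniz rule, it suffices to test it on elements of $P_\Phi$.

\subsection{Filtrations}\label{sec:filt}
Let $u=(u_0,\dots,u_3)$ be positive integer weights for the variables. Let $\Phi_u$ be the part of $\Phi$ of highest $u$-degree, and let $b$ be that degree. Put
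\[R_u=A/(\Phi_u),\qquad a(u)=\sum u_i-b.\]
We consider only those $u$ for which $R_u$ is a normal domain.

For $0\ne f\in P_\Phi$, let $\deg_uf$ be the least $u$-degree of a representative of $f$. The associated graded ring is $R_u$, and we write $\bar f\in R_u$ for the leading form of $f$. Since $R_u$ is a domain of dimension three, $-\deg_u$ is a divisorial valuation. The bracket lowers $\deg_u$ by at least $a(u)$, and by exactly $a(u)$ on a suitable triple of variables. Hence $w(-\deg_u)=-a(u)$. For $u=(d_0,\dots,d_3)$ we write $\deg$ for $\deg_u$. In that case $R_u=P_\Omega$ and $w(-\deg)=-1$.

Now consider the hypersurface
\[\mathcal X=\{z^b\,\Phi(X_0/z^{u_0},\dots,X_3/z^{u_3})=0\}\subset\mathbb A^5.\]
The substitution $X_i=x_iz^{u_i}$ identifies its open part $z\ne0$ with $\Spec P_\Phi\times\mathbb G_m$. The divisor $z=0$ is $Y=\Spec R_u$. Hence $\mathcal X$ is a normal Gorenstein variety.

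Let $\nu$ be a divisorial valuation of the fraction field $Q(P_\Phi)$. Choose $\lambda\in\QQ_{>0}$ with $\nu(x_i)+\lambda u_i\ge0$ for all $i$. Then the valuation $\tilde\nu$ of Lemma \ref{lem:weights}(3) has a center on $\mathcal X$, and this center lies in $Y$. We denote it by $Z(\nu,\lambda)$. It is an irreducible cone, because $\tilde\nu$ is invariant under rescaling $z$. The $i$th coordinate vanishes on it if and only if $\nu(x_i)+\lambda u_i>0$.

\begin{lemma}\label{lem:compare}
Let $0\ne f\in P_\Phi$ and $t\in\QQ_{>0}$. If $(Y,t\divv\bar f)$ is lc at some point of $Z(\nu,\lambda)$, then
\begin{equation}\label{eq:compare}
w(\nu)-t\nu(f)\ \ge\ \lambda\,\bigl(t\deg_uf-a(u)\bigr).
\end{equation}
\end{lemma}

\begin{proof}
The function $\tilde f=z^{\deg_uf}f$ is regular on $\mathcal X$ and restricts to $\bar f$ on $Y$. Apply Theorem \ref{thm:ioa} in a neighborhood of the given point. It shows that $(\mathcal X,Y+t\divv\tilde f)$ is lc at the generic point of $Z(\nu,\lambda)$.

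The canonical sheaf of $\mathcal X$ is generated by
\[\frac{dX_1\wedge dX_2\wedge dX_3\wedge dz}{z^{b-u_0}\,\partial_0\Phi}=\pm z^{a(u)+1}\,\omega\wedge\frac{dz}{z}.\]
By Lemma \ref{lem:weights}(3), the log discrepancy of $\tilde\nu$ for the above pair is
\[w(\nu)+(a(u)+1)\lambda-\lambda-t\bigl(\lambda\deg_uf+\nu(f)\bigr).\]
This number is nonnegative, which is \eqref{eq:compare}.
\end{proof}

\section{Classification of degenerate potentials}

\begin{definition}
A point $p\in S$ is \emph{special} if $(S,T)$ is not lc at $p$ for some $T\in|-K_S|$.
\end{definition}

\begin{lemma}\label{lem:normal}
Let $p$ be special, with curve $T$. After a graded change of variables we have $p=(0:0:0:1)$, $T=\{x_0=0\}$, and
\[\Omega=x_0x_3^{n-1}+G(x_1,x_2,x_3)+x_0H,\]
where $G$ appears in Table \ref{tab} and $H$ does not contain the monomial $x_3^{n-1}$.
\end{lemma}

\begin{proof}
Choose $x_0$ to be an equation of $T$, and put $G=\Omega|_{x_0=0}$. The point $p$ is a singular point of $T$ and is not a node.

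\textbf{Case 1:} $n=3$. A plane section of a smooth surface in $\PP^3$ is reduced. So $T$ consists of three concurrent lines, or of a conic and a tangent line, or it is a cuspidal cubic. The standard equations of these curves give the first three rows.

\textbf{Case 2:} $n=4$. Write $\Omega=x_2^2+q(x_0,x_1,x_3)$, where $q$ defines a smooth plane quartic. The nonzero binary form $q(0,x_1,x_3)$ has a root of multiplicity at least three below $p$. It is therefore equivalent to $x_1^4$ or to $x_1^3x_3$.

\textbf{Case 3:} $n=6$. Write $\Omega=x_2^2+x_1^3+q_4(x_0,x_3)x_1+q_6(x_0,x_3)$. The Weierstrass curve $T$ is cuspidal, so $q_4$ and $q_6$ vanish at $x_0=0$.

In each case all partial derivatives of $G$ vanish at $(0,0,0,1)$. Hence $\partial_0\Omega$ does not vanish there. So $x_0x_3^{n-1}$ occurs in $\Omega$, and we rescale $x_0$ to make its coefficient one.
\end{proof}

Fix a special point and coordinates as in Lemma \ref{lem:normal}. Put
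\[\Omega_0=x_0x_3^{n-1}+G,\qquad R=A/(\Omega_0).\]
Give $x_i$ the bidegree $(d_i,e_i)$ from Table \ref{tab}, and set $h=e_3$ and $e_*=\min(e_1,e_2,e_3)$.

\begin{lemma}\label{lem:table}
\
\begin{enumerate}
\item $\Omega_0$ has bidegree $(n,(n-1)h)$, and $\sum e_i=(n-1)h+1$.
\item We have $2d_i\le e_i\le hd_i$ for $i=1,2,3$, and $e_i=hd_i$ only for $i=3$. Moreover $h\le e_*^2$.
\item There are a finite group $\Gamma\subset\mathrm{SL}_2(\kk)$ with no invariant line in $\kk^2$, and homogeneous generators $I_1,I_2,I_3$ of $\kk[y_1,y_2]^\Gamma$ of degrees $2e_1,2e_2,2e_3$, whose defining relation is $\Omega_0(1,I_1,I_2,I_3)=0$.
\item $R$ is a normal domain.
\item Let $N,M$ be positive integers and $u_i=Nd_i+Me_i$. Then $\Phi_u=\Omega_0$ and $a(u)=N+M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (1) and (2) are read off from the table.

(3) In the second and third rows, complete the square in $x_3$. Up to a graded change of variables, all six equations are then Klein's relations for the binary polyhedral groups of the indicated types; see \cite[\S6]{Sl}. These groups are nonabelian, so they act irreducibly.

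(4) The polynomial $\Omega_0$ is linear in $x_0$, and $x_3\nmid G$, so $\Omega_0$ is irreducible. At a singular point we have $x_3=0$, and the remaining partial derivatives then force $x_1=x_2=0$. Thus the singular locus has codimension two.

(5) By (2), a monomial of $x_0H$ has bidegree $(n,e)$ with $e<(n-1)h$. A monomial of $\Phi-\Omega$ has bidegree $(d,e)$ with $d<n$ and $e\le(n-1)h$. So $\Phi_u=\Omega_0$. The value of $a(u)$ follows from (1) and $\sum d_i=n+1$.
\end{proof}

We denote the weight in part (5) by $u(N,M)$. We also write $u(1,0)$ for the original weight $(d_0,\dots,d_3)$.

Order monomials by first degree, then by second degree, and then lexicographically starting with $x_0$. The leading monomial of each of $\Phi$, $\Omega$ and $\Omega_0$ is $x_0x_3^{n-1}$. So the monomials not divisible by $x_0x_3^{n-1}$ form a basis of each of $P_\Phi$, $P_\Omega$ and $R$.

\begin{definition}\label{def:psi}
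For $0\neq f\in P_\Phi$, let $\Supp f$ be the set of bidegrees of the monomials that occur when $f$ is written in this basis. Define
\[\psi_f(s)=\max_{(d,e)\in\Supp f}\bigl((1-s)d+se\bigr),\qquad 0\le s\le1.\]
\end{definition}

The function $\psi_f$ is convex and piecewise linear, with rational break points. For $u=u(N,M)$, the terms of highest $u$-degree in the expansion of $f$ have nonzero sum in $R_u$. This sum is therefore the leading form $\bar f$, and
\begin{equation}\label{eq:psi}
\psi_f\Bigl(\frac{M}{N+M}\Bigr)=\frac{\deg_uf}{N+M}.
\end{equation}
In particular, $\psi_f(0)=\deg f$ and $\psi_{fg}=\psi_f+\psi_g$.

\section{Valuations of negative weight}

\subsection{Invariant plane curves}
Let $\Gamma$ be as in Lemma \ref{lem:table}(3). Its nonconstant homogeneous invariants have degree at least $2e_*$.

\begin{lemma}\label{lem:plane}
Let $N\ge1$ and $0\ne g\in\kk[y_1,y_2]^\Gamma$. Assume that the degrees of the nonzero homogeneous components of $g$ are congruent modulo $2N$. Let $2e_-$ be the least and $2e_+$ the greatest of them. Let $t\in\QQ_{>0}$ satisfy
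\begin{equation}\label{eq:plane}
te_-\le1\le te_+,\qquad te_+\le N+1,\qquad te_+\le\max(N,e_*).
\end{equation}
Then $dy_1\wedge dy_2/g^t$ is logarithmic.
\end{lemma}

\begin{proof}
Let $\Gamma'$ be the group generated by $\Gamma$ and the scalar matrices $\mu_{2N}$. Then $g$ is a semi-invariant of $\Gamma'$.

We first show that the multiplicity $c$ of any irreducible factor of $g$ satisfies $tc\le1$. Let $\gamma$ be the product of the pairwise nonproportional $\Gamma'$-translates of that factor. Then $\gamma$ is a semi-invariant, and $\gamma^c$ divides $g$. If $\gamma(0)=0$, the lowest component of $\gamma$ has degree at least two, because $\Gamma$ has no invariant line. Hence $c\le e_-$. If $\gamma(0)\ne0$, then $\gamma$ is invariant under $\Gamma'$, so its highest component has degree at least $2\max(N,e_*)$. Hence $c\max(N,e_*)\le e_+$. In both cases \eqref{eq:plane} gives $tc\le1$.

Let $\tilde Y$ be the blow-up of $\PP^2\supset\mathbb A^2$ at the origin. Write $E_-$ for the exceptional curve, $E_+$ for the line at infinity, and $\tilde C$ for the strict transform of the divisor of zeros of $g$. Then
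\[\tilde B:=t\divv g-\divv(dy_1\wedge dy_2)=(2te_--1)E_-+(3-2te_+)E_++t\tilde C.\]
We must prove that $(\tilde Y,\tilde B)$ is lc.

The group $\mu_{2N}$ fixes $E_\pm$ pointwise and acts freely elsewhere. Let $\pi:\tilde Y\to Y$ be the quotient. Then $Y$ is the Hirzebruch surface $\mathbb F_{2N}$, with negative section $C_-=\pi(E_-)$. Put $C_+=\pi(E_+)$, and write $\tilde C=\pi^*C$. The Hurwitz formula gives $K_{\tilde Y}+\tilde B=\pi^*(K_Y+B)$, where
\[B=\Bigl(1-\frac{1-te_-}{N}\Bigr)C_-+\Bigl(1-\frac{te_+-1}{N}\Bigr)C_++tC.\]
By \eqref{eq:plane} and the bound on multiplicities, all coefficients of $B$ lie in $[0,1]$. Moreover, $B$ is $\Gamma$-invariant and $K_Y+B\sim_\QQ0$. By \cite[Proposition 5.20]{KM}, it suffices to show that $(Y,B)$ is lc.

Suppose that it is not. Since $-(K_Y+C_-)$ is ample, so is $-(K_Y+\beta C_-)$ for some rational $\beta\in(0,1)$. For small rational $\epsilon>0$, put
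\[B_\epsilon=(1-\epsilon)B+\epsilon\beta C_-.\]
Then $(Y,B_\epsilon)$ is not lc, $-(K_Y+B_\epsilon)$ is ample, and all coefficients of $B_\epsilon$ lie in $[0,1)$. The non-klt locus is thus finite and nonempty. By Theorem \ref{thm:conn} it is a single point, which $\Gamma$ must fix. The image of this point under the ruling $Y\to\PP^1$ is a $\Gamma$-invariant line in $\kk^2$, a contradiction.
\end{proof}

\subsection{Semistable leading forms}
Keep the special point of Section 2. Let $N,M$ be coprime positive integers and $u=u(N,M)$.

\begin{definition}
A nonconstant $u$-homogeneous element of $R$ is \emph{semistable} if it has a nonzero bihomogeneous component of bidegree $(d,e)$ with $e\le d$, and also one with $e\ge d$. The two components may coincide.
\end{definition}

\begin{proposition}\label{pro:semistable}
Let $F\in R$ be semistable of $u$-degree $m$, and let $t=(N+M)/m$. Then $(\Spec R,t\divv F)$ is lc.
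\end{proposition}

\begin{proof}
Put $g=F(1,I_1,I_2,I_3)$. The bidegrees $(d,e)$ of the nonzero components of $F$ satisfy $Nd+Me=m$. So the values of $e$ are distinct, and they are congruent modulo $N$. A nonzero bihomogeneous element of the domain $R$ stays nonzero modulo $x_0-1$. Hence a component of bidegree $(d,e)$ gives a nonzero component of $g$ of degree $2e$.

We check \eqref{eq:plane}. We have $te-1=N(e-d)/m$, so semistability means that $te_-\le1\le te_+$. Lemma \ref{lem:table}(2) gives $e\le hd$, and therefore
\[te_+\le\frac{h(N+M)}{N+hM}\le\frac{h(N+1)}{N+h}\le N+1.\]
The function $x\mapsto h(x+1)/(x+h)$ is increasing for $x>0$, and it is at most $x$ once $x^2\ge h$. Since $e_*^2\ge h$, evaluation at $x=\max(N,e_*)$ gives $te_+\le\max(N,e_*)$. By Lemma \ref{lem:plane}, $dy_1\wedge dy_2/g^t$ is logarithmic.

Define $R\to\kk[z,y_1,y_2]$ by $x_0\mapsto z^N$ and $x_i\mapsto z^{u_i}I_i$ for $i=1,2,3$. The image has dimension three. So the map is injective, and it gives a finite extension of fraction fields. It sends $F$ to $z^mg$. It sends the generator $\omega_R=dx_0\wedge dx_1\wedge dx_2/\partial_3\Omega_0$ of the canonical sheaf to
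\[Nz^{N+M}\,\frac{dz}{z}\wedge\frac{dI_1\wedge dI_2}{(\partial_3\Omega_0)(1,I_1,I_2,I_3)}.\]
The last factor is the pullback of the residue form of $\mathbb A^2/\Gamma$. The quotient map is \'etale away from the origin, so this factor is a nonzero constant multiple of $dy_1\wedge dy_2$. Since $tm=N+M$, the powers of $z$ cancel in $\omega_R/F^t$. Lemma \ref{lem:weights}(1,2) now shows that $\omega_R/F^t$ is logarithmic.
\end{proof}

\begin{corollary}\label{cor:semistable}
If $f\in P_\Phi$ has a semistable $u$-leading form, then $\omega/f^t$ is logarithmic for $t=(N+M)/\deg_uf$.
\end{corollary}

\begin{proof}
Given a divisorial valuation $\nu$, choose any sufficiently large $\lambda$. Lemma \ref{lem:compare} applies by Proposition \ref{pro:semistable}, and the right side of \eqref{eq:compare} is zero.
\end{proof}

The next lemma deals with the endpoint $s=0$.

\begin{lemma}\label{lem:endpoint}
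Let $f\in P_\Phi$ have degree $m>0$ and leading form $\bar f\in P_\Omega$. Put $D=\frac1m\divv_S\bar f$. If $\Supp f$ contains a point $(m,e)$ with $e\ge m$, then $(S,D)$ is lc at $p$.
\end{lemma}

\begin{proof}
Take $e$ maximal, and put $f_1=x_0^{e-m}\bar f\in P_\Omega$. The $u(1,1)$-leading form of $f_1$ is bihomogeneous of bidegree $(e,e)$, hence semistable. Corollary \ref{cor:semistable}, applied with $\Phi=\Omega$, shows that $(\Spec P_\Omega,\frac1e\divv f_1)$ is lc. Therefore $(S,D_1)$ is lc, where
\[D_1=\tfrac1e\divv_Sf_1=\tfrac me\,D+\bigl(1-\tfrac me\bigr)T.\]
In particular $D\ne T$.

Let $c$ be maximal such that $D-cT$ is effective. Then $0\le c<1$. The effective divisor $D_0=(D-cT)/(1-c)\sim_\QQ-K_S$ omits a component of $T$. So $(S,D_0)$ is lc at $p$ by Theorem \ref{thm:cpw}.

Now $D=(1-c)D_0+cT$, and $D_1=(1-c_1)D_0+c_1T$ for some $c_1\ge c$. Thus $D$ is a convex combination of $D_0$ and $D_1$, both of which are lc at $p$.
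\end{proof}

\subsection{The main bound}

\begin{theorem}\label{thm:bound}
Let $\nu$ be a divisorial valuation of $Q(P_\Phi)$ such that $w(\nu)=-1$ and $\nu(f)<0$ for all $f\in P_\Phi\setminus\kk$. Then one of the following holds.
\begin{enumerate}
\item $-\nu(f)\ge\deg f$ for all $f\in P_\Phi\setminus\kk$.
\item There is a special point $p$ such that, for the functions $\psi_f$ attached to $p$,
\[-\nu(f)\ge\min_{0\le s\le1}\psi_f(s)\quad\text{for all }f\in P_\Phi\setminus\kk.\]
\end{enumerate}
\end{theorem}

\begin{proof}
Use the original grading and $\lambda=\max_i(-\nu(x_i)/d_i)>0$. Then $Z(\nu,\lambda)\subset\Spec P_\Omega$ is an irreducible cone other than the vertex. Choose a point $p\in S$ in its projectivization. For $f$ of degree $m>0$, Lemma \ref{lem:compare} with $t=1/m$ gives the implication
\begin{equation}\label{eq:local}
\bigl(S,\tfrac1m\divv_S\bar f\bigr)\text{ is lc at }p\quad\Longrightarrow\quad-\nu(f)\ge m.
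\end{equation}
If $p$ is not special, the condition on the left always holds by Theorem \ref{thm:cpw}, and we obtain (1).

Assume that $p$ is special, and change coordinates as in Lemma \ref{lem:normal}. Fix $f\in P_\Phi\setminus\kk$, and let $s$ be the smallest point of $[0,1]$ at which $\psi_f$ attains its minimum. We show that $-\nu(f)\ge\psi_f(s)$. Recall that the affine function attached to $(d,e)\in\Supp f$ has slope $e-d$.

\smallskip
\noindent\textbf{Case 1:} $s=0$. The right derivative of $\psi_f$ at $0$ is nonnegative. So $\Supp f$ contains a point $(m,e)$ with $m=\deg f$ and $e\ge m$. Lemma \ref{lem:endpoint} and \eqref{eq:local} give $-\nu(f)\ge m=\psi_f(0)$.

\smallskip
\noindent\textbf{Case 2:} $0<s<1$. Write $s=M/(N+M)$ with $N,M$ coprime positive integers. The left derivative of $\psi_f$ at $s$ is negative, and the right derivative is nonnegative. Hence the $u(N,M)$-leading form of $f$ is semistable. By Corollary \ref{cor:semistable} and \eqref{eq:psi}, we have $-1-\nu(f)/\psi_f(s)\ge0$, as required.

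\smallskip
\noindent\textbf{Case 3:} $s=1$. Let $(d,e)\in\Supp f$ define the last linear piece of $\psi_f$. Then $e<d$ and $\psi_f(1)=e$. We may assume $e>0$, since $-\nu(f)>0$.

Take $u=u(1,M)$ with $M$ large. The leading form $\bar f\in R$ is then bihomogeneous of bidegree $(d,e)$. By Lemma \ref{lem:table}(2), each of its monomials is divisible by $x_0^{d-e}$. So $\bar f=x_0^{d-e}F$, where $F$ has bidegree $(e,e)$. By Proposition \ref{pro:semistable}, the pair $(\Spec R,\frac1e\divv\bar f)$ is lc on the open set $x_0\ne0$.

Put $\lambda'=-\nu(x_0)>0$. As $M$ is large, $\nu(x_i)+\lambda'u_i\ge0$ for all $i$, with equality for $i=0$. So $Z(\nu,\lambda')$ meets the open set $x_0\ne0$. Lemma \ref{lem:compare} yields
\[-1-\frac{\nu(f)}e\ \ge\ \lambda'\Bigl(\frac{d+Me}e-(1+M)\Bigr)=\lambda'\Bigl(\frac de-1\Bigr)>0.\]
Thus $-\nu(f)>e=\psi_f(1)$.
\end{proof}

\section{Automorphism groups}

\subsection{Affine hypersurfaces}

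\begin{theorem}\label{thm:filtered}
Every algebra isomorphism $\phi:P_{\Phi'}\to P_\Phi$ is induced by a filtered automorphism $\theta$ of $A$ with $\theta(\Phi')\in\kk^\times\Phi$.
\end{theorem}

\begin{proof}
The units of $P_\Phi$ are the nonzero constants, since its associated graded ring is a connected graded domain. Hence $\phi$ carries the generator of the canonical sheaf of $\Spec P_{\Phi'}$ to a scalar multiple of $\omega$. So $\phi$ preserves weights of valuations. It follows that
\[\nu=-\deg\circ\,\phi^{-1}\]
satisfies the hypotheses of Theorem \ref{thm:bound}. We claim that $\deg f\le-\nu(f)$ for all nonconstant $f\in P_\Phi$.

In case (1) of that theorem there is nothing to prove, so assume case (2). The two variables of $P_{\Phi'}$ with indices $0$ and $3$ have degree one. They are algebraically independent, because $\Phi'$ involves all four variables. So their images do not both lie in the subalgebra $\kk[x_0]$ of $P_\Phi$ attached to $p$. We thus find $\ell\in P_\Phi\setminus\kk[x_0]$ with $\nu(\ell)=-1$.

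The expansion of $\ell$ contains a monomial involving $x_1$, $x_2$ or $x_3$. Its bidegree $(d,e)$ has $d\ge1$ and $e\ge2$. Hence $\psi_\ell(s)\ge1+s$ on $[0,1]$.

Let $f$ be nonconstant and $m=-\nu(f)$, a positive integer. Choose $c\in\kk^\times$ such that no monomial cancels in the expansion of $f_c=f+c\ell^m$. Then $-\nu(f_c)\le m$ and
\[\psi_{f_c}(s)=\max\bigl(\psi_f(s),\,m\psi_\ell(s)\bigr)\ge m(1+s).\]
By Theorem \ref{thm:bound}(2), we have $\psi_{f_c}(s)\le m$ for some $s$. This forces $s=0$, and then $\deg f=\psi_f(0)\le m$. The claim is proved.

Applying the claim to $\phi^{-1}$ as well, we see that $\phi$ preserves degrees. An element of $P_\Phi$ or $P_{\Phi'}$ of degree less than $n$ has a unique representative of that degree in $A$. Since $d_i<n$, the maps $\phi$ and $\phi^{-1}$ lift to mutually inverse filtered automorphisms $\theta$ and $\theta^{-1}$ of $A$. Finally, $\theta(\Phi')$ generates the ideal $(\Phi)$.
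\end{proof}

\subsection{Fibers of a potential}

\begin{lemma}\label{lem:koszul}
A homogeneous derivation of $A$ of degree at most zero that annihilates $\Omega$ is zero.
\end{lemma}

\begin{proof}
The partial derivatives of $\Omega$ form a regular sequence. So the $A$-module of derivations annihilating $\Omega$ is generated by the elements $(\partial_j\Omega)\partial_i-(\partial_i\Omega)\partial_j$ with $i\ne j$. These have degree $n-d_i-d_j\ge1$.
\end{proof}

\begin{theorem}\label{thm:graded}
\
\begin{enumerate}
\item For $\xi,\xi'\in\kk$, every isomorphism $P_{\Omega'-\xi'}\to P_{\Omega-\xi}$ is induced by a graded automorphism $\theta$ of $A$ with $\theta(\Omega')\in\kk^\times\Omega$.
\item The group $G_\Omega$ is finite, and $\Aut(P_{\Omega-\xi})=G_\Omega$ for $\xi\ne0$.
\item Every automorphism $\phi$ of $A$ with $\phi(\Omega)\in\kk^\times\Omega$ is graded.
\end{enumerate}
\end{theorem}

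\begin{proof}
(1) Theorem \ref{thm:filtered} provides a filtered $\theta$ with $\theta(\Omega'-\xi')=c(\Omega-\xi)$. Its graded part $\theta_0$ sends $\Omega'$ to $c\Omega$. So $\rho=\theta\theta_0^{-1}$ satisfies $\rho(\Omega)-\Omega\in\kk$, and $\rho(x_i)-x_i$ has degree less than $d_i$.

Suppose $\rho\neq\mathrm{id}$. Let $r\ge1$ be minimal such that the components $\delta_i$ of $\rho(x_i)$ of degree $d_i-r$ are not all zero. Then $r<n$. The component of $\rho(\Omega)$ of degree $n-r$ is $\sum\delta_i\partial_i\Omega$, so this sum vanishes. This contradicts Lemma \ref{lem:koszul}. Hence $\theta=\theta_0$, and comparing constant terms gives $\xi'=c\xi$.

(2) The linear algebraic group $G_\Omega$ has zero Lie algebra by Lemma \ref{lem:koszul}, so it is finite. If $\Omega'=\Omega$ and $\xi'=\xi\ne0$, then $c=1$ in the proof of (1). The action of $G_\Omega$ on $P_{\Omega-\xi}$ is faithful because $d_i<n$.

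(3) As in \cite[Theorem 3.9]{HTWZ1}, we restrict to the fibers of $\Omega$. After composing with a scaling $x_i\mapsto\zeta^{d_i}x_i$, we may assume $\phi(\Omega)=\Omega$. For each $\xi\ne0$, the map $\phi$ agrees on $P_{\Omega-\xi}$ with an element of $G_\Omega$. One element $\theta$ occurs for infinitely many $\xi$. Then $\phi(x_i)-\theta(x_i)$ is divisible by infinitely many of the polynomials $\Omega-\xi$, and so it is zero.
\end{proof}

\subsection{Complements}

\begin{theorem}\label{thm:complement}
Every isomorphism $\PP\setminus S\to\PP\setminus S'$ extends to an automorphism of $\PP$. Moreover, $\Aut(\PP\setminus S)\cong G_\Omega/\mu_n$.
\end{theorem}

\begin{proof}
The data are defined over a countable algebraically closed subfield of $\kk$, and extendability is unaffected by a change of base field. So we may assume $\kk=\mathbb C$.

Put $X=\Spec P_{\Omega-1}$. Then $\PP\setminus S=X/\mu_n$, where $\mu_n$ acts through the grading. The points of $X$ with nontrivial stabilizer are the finitely many points above the singular points of $\PP$. Let $X^\circ$ be their complement.

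The smooth threefold $X$ is the Milnor fiber of an isolated weighted homogeneous singularity. It is simply connected \cite[Theorem 6.5 and \S9]{Mi}, and hence so is $X^\circ$. Thus $X^\circ$ is the universal cover of the smooth locus of $\PP\setminus S$.

The same holds for $X'=\Spec P_{\Omega'-1}$. A given isomorphism of complements therefore lifts to an isomorphism of finite \'etale covers $X^\circ\to X'^\circ$. By normality, this extends to an isomorphism $X\to X'$. Theorem \ref{thm:graded}(1) shows that it is induced by a graded automorphism of $A$, which gives the required automorphism of $\PP$.

For $S'=S$, the lifts form the group $G_\Omega$, and the lifts of the identity form $\mu_n$.
\end{proof}

\begin{example}
Let $\Omega=x_0^3+x_1^3+x_2^3+x_3^3$. The Hessian of $\Omega$ is a multiple of $x_0x_1x_2x_3$, so $G_\Omega$ permutes the coordinate hyperplanes. Hence the affine Fermat cubic threefold $\Omega=1$ has automorphism group $\mu_3^4\rtimes\mathfrak S_4$, of order $1944$. The complement of the Fermat cubic surface in $\PP^3$ has exactly $648$ automorphisms.
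\end{example}

In the proof of Theorem \ref{thm:filtered}, surjectivity of $\phi$ guarantees that $\nu$ is negative on every nonconstant function. Case 3 of Theorem \ref{thm:bound} depends on this, and so the following question remains.

\begin{question}
Is every \'etale endomorphism of $\Spec P_{\Omega-1}$ an automorphism?
\end{question}

\begin{thebibliography}{HTWZ3}

\bibitem[AG]{AG} I. Arzhantsev and S. Gaifullin, \emph{The automorphism group of a rigid affine variety}, Math. Nachr. \textbf{290} (2017), 662--671.

\bibitem[CDP]{CDP} I. Cheltsov, A. Dubouloz and J. Park, \emph{Super-rigid affine Fano varieties}, Compos. Math. \textbf{154} (2018), 2462--2484.

\bibitem[CPPZ]{CPPZ} I. Cheltsov, J. Park, Yu. Prokhorov and M. Zaidenberg, \emph{Cylinders in Fano varieties}, EMS Surv. Math. Sci. \textbf{8} (2021), 39--105.

\bibitem[CPW]{CPW} I. Cheltsov, J. Park and J. Won, \emph{Affine cones over smooth cubic surfaces}, J. Eur. Math. Soc. \textbf{18} (2016), 1537--1564.

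\bibitem[CS]{CS} I. Cheltsov and C. Shramov, \emph{On exceptional quotient singularities}, Geom. Topol. \textbf{15} (2011), 1843--1882.

\bibitem[DK]{DK} A. Dubouloz and T. Kishimoto, \emph{Log-uniruled affine varieties without cylinder-like open subsets}, Bull. Soc. Math. France \textbf{143} (2015), 383--401.

\bibitem[FJ]{FJ} C. Favre and M. Jonsson, \emph{Eigenvaluations}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{40} (2007), 309--349.

\bibitem[FR]{FR} G. Freudenburg and P. Russell, \emph{Open problems in affine algebraic geometry}, in: Affine algebraic geometry, Contemp. Math. \textbf{369}, Amer. Math. Soc., 2005, 1--30.

\bibitem[GZ]{GZ} K. R. Goodearl and J. J. Zhang, \emph{Poisson fields of two variables}, arXiv:2605.24835.

\bibitem[HTWZ1]{HTWZ1} H. Huang, X. Tang, X. Wang and J. J. Zhang, \emph{Weighted Poisson polynomial rings in dimension three}, arXiv preprint, September 2023.

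\bibitem[HTWZ2]{HTWZ2} H. Huang, X. Tang, X. Wang and J. J. Zhang, \emph{Poisson valuations}, arXiv:2309.05511.

\bibitem[HTWZ3]{HTWZ3} H. Huang, X. Tang, X. Wang and J. J. Zhang, \emph{Valuation method for Nambu--Poisson algebras}, arXiv preprint, 2023.

\bibitem[Ka]{Ka} M. Kawakita, \emph{Inversion of adjunction on log canonicity}, Invent. Math. \textbf{167} (2007), 129--133.

\bibitem[KPZ]{KPZ} T. Kishimoto, Yu. Prokhorov and M. Zaidenberg, \emph{Unipotent group actions on del Pezzo cones}, Algebr. Geom. \textbf{1} (2014), 46--56.

\bibitem[Ko]{Ko} J. Koll\'ar et al., \emph{Flips and abundance for algebraic threefolds}, Ast\'erisque \textbf{211} (1992).

\bibitem[KM]{KM} J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Tracts in Math. \textbf{134}, Cambridge Univ. Press, 1998.

\bibitem[MTU]{MTU} L. Makar-Limanov, U. Turusbekova and U. Umirbaev, \emph{Automorphisms of elliptic Poisson algebras}, Contemp. Math. \textbf{483}, Amer. Math. Soc., 2009, 169--177.

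\bibitem[Mi]{Mi} J. Milnor, \emph{Singular points of complex hypersurfaces}, Ann. of Math. Studies \textbf{61}, Princeton Univ. Press, 1968.

\bibitem[Sl]{Sl} P. Slodowy, \emph{Simple singularities and simple algebraic groups}, Lecture Notes in Math. \textbf{815}, Springer, 1980.

\end{thebibliography}

\end{document}
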